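\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]

\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\madm}{\mathfrak{m}_{ADM}}
\newcommand{\mD}{\mathfrak{m}_{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{Cap}

\begin{document}

\title[Monotonicity for $p$-capacitary functions in spin manifolds]{Monotonicity for $p$-capacitary functions in spin manifolds with nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a monotone quantity along the level sets of $p$-capacitary functions in asymptotically flat spin manifolds with nonnegative scalar curvature. The dimension $n\ge3$ is arbitrary, the level sets may be disconnected, and the quantity is constant only on Schwarzschild manifolds. A spinor that solves an anisotropic Dirac equation replaces the Gauss--Bonnet theorem. Letting $p\to1$ gives a sharp Penrose inequality for boundaries that need not be minimal, and in particular a spinorial proof of the Riemannian Penrose inequality. The same identity yields a Geroch-type monotonicity for inverse mean curvature flow in all dimensions.
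\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $n\ge3$, $\omega$ is the area of the unit sphere $\mathbb{S}^{n-1}$, and
$$s:=\frac{n-2}{n-1}.$$
The Riemannian Penrose inequality bounds the mass of an asymptotically flat $n$-manifold with nonnegative scalar curvature by the area of its outward minimizing minimal boundary:
\begin{equation}\label{RPI}
\madm\ge\frac12\Big(\frac{|\partial M|}{\omega}\Big)^{s}.
\end{equation}
For $n=3$ and connected boundary, Huisken--Ilmanen \cite{HI} deduced it from Geroch's monotonicity of the Hawking mass \cite{G}. The conformal flow gives the general case, by Bray \cite{Br} for $n=3$, Bray--Lee \cite{BL} for $n\le7$ and Bi--Zhu \cite{BZ} for all $n$.

Potential theory offers many relatives of Geroch's formula. For harmonic functions they are due to Munteanu--Wang \cite{MW}, Agostiniani--Mazzieri--Oronzio \cite{AMO} and Miao \cite{M}. For $p$-harmonic functions they are due to Agostiniani--Mantegazza--Mazzieri--Oronzio \cite{AMMO}, who recovered the theorem of \cite{HI} as $p\to1$, and to Hirsch--Miao--Tam \cite{HMT}. Xia--Yin--Zhou \cite{XYZ} found the versions whose model is a Schwarzschild manifold outside a round sphere; see also Mazurowski--Yao \cite{MY}. All these formulas control the intrinsic curvature of a level set by the Gauss--Bonnet theorem. They therefore need $n=3$, and their sharp forms need connected level sets.

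Witten's proof of the positive mass theorem \cite{W} has neither restriction. Herzlich \cite{He} adapted it to manifolds with boundary, but his version of \eqref{RPI} has a nonoptimal constant that depends on the manifold. Raulot \cite{R} used the same method to bound the mass by the harmonic capacity.

Here we join the two methods and remove both restrictions from the level set method on spin manifolds. We first fix the setting.

We call $(M^n,g)$ an \emph{exterior region} if it is a connected, complete Riemannian spin manifold with compact nonempty boundary $\Sigma$ and one end, its scalar curvature $R$ is nonnegative and integrable, and the end has coordinates in which
$$g_{ij}=\delta_{ij}+O_2(r^{-\tau}),\qquad r=|x|,\quad \tau>\tfrac{n-2}{2}.$$
The boundary may be disconnected. The ADM mass is
$$\madm=\frac{1}{2(n-1)\omega}\lim_{r\to\infty}\int_{\{|x|=r\}}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x^i}{r}.$$
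The mean curvature $H$ of $\Sigma$ is taken with respect to the normal $\nu$ that points into $M$. We write $|\Sigma|_*$ for the infimum of the areas of closed hypersurfaces enclosing $\Sigma$. Thus $\Sigma$ is outward minimizing exactly when $|\Sigma|_*=|\Sigma|$.

For $1<p<n$, the $p$-capacitary function $u$ is the weak solution of
\begin{equation}\label{plap}
\dv(|\n u|^{p-2}\n u)=0\ \text{ in }M,\qquad u=0\ \text{ on }\Sigma,\qquad u\to1\ \text{ at infinity}.
\end{equation}
It is $C^{1,\beta}$, and it is smooth where $\n u\neq0$, which includes a neighborhood of $\Sigma$. On every regular level set $\Sigma_t=\{u=t\}$ we have $\int_{\Sigma_t}|\n u|^{p-1}=\capa_p$, the $p$-capacity of $\Sigma$. Moreover,
\begin{equation}\label{asym}
u=1-\frac1\alpha\Big(\frac{\capa_p}{\omega}\Big)^{\frac1{p-1}}r^{-\alpha}+o_2(r^{-\alpha}),\qquad \alpha=\frac{n-p}{p-1}.
\end{equation}
The $C^0$ expansion is \cite[Theorem 1.1]{BFM}. It may be differentiated twice, by rescaling and the interior estimates in \cite[Section 2.1]{BFM}. In particular the critical set of $u$ is compact.

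Let $D_\Sigma$ be the Dirac operator of the induced spin structure. We call a smooth function $H_0$ on $\Sigma$ \emph{admissible} if, on each component, either $H_0\equiv0$, or $H_0>0$ and the equation
\begin{equation}\label{eig}
D_\Sigma\phi=\tfrac{\lambda}{2}H_0\,\phi
\end{equation}
has no nonzero solution with $|\lambda|<1$. This is an intrinsic condition, and Remark \ref{rem:adm} gives examples.

Our main inequality is the following.

\begin{Theorem}\label{thm:main}
Let $(M^n,g)$ be an exterior region, let $1<p<n$ and let $u$ solve \eqref{plap}. For $\mu\ge0$ put
\begin{equation}\label{rho}
\rho:=2\mu\Big(\frac{\omega|\n u|^{p-1}}{\capa_p}\Big)^{s}.
\end{equation}
Assume that
\begin{equation}\label{small}
\sup_M\rho<\frac{4}{4+(p-1)s},
\end{equation}
and that for some admissible $H_0$,
\begin{equation}\label{bdry}
\frac{H}{\sqrt{1-\rho}}\le H_0\quad\text{on }\Sigma.
\end{equation}
Then $\madm\ge\mu$. If $\mu>0$, equality holds if and only if $(M,g)$ is the Schwarzschild manifold of mass $\mu$ outside a round sphere.
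\end{Theorem}

In the limit $p\to1$ the condition \eqref{small} disappears.

\begin{Theorem}\label{thm:penrose}
Let $(M^n,g)$ be an exterior region. If $H\le kH_0$ on $\Sigma$ for some admissible $H_0$ and some constant $k\in[0,1]$, then
\begin{equation}\label{DP}
\madm\ge\frac{1-k^2}{2}\Big(\frac{|\Sigma|_*}{\omega}\Big)^{s}.
\end{equation}
For every $k$, equality is attained by a Schwarzschild manifold outside a round sphere.
\end{Theorem}

\begin{Remark}\label{rem:adm}\
\begin{itemize}
\item[(i)] Taking $H_0=0$ and $k=0$ gives \eqref{RPI} for spin manifolds, with any number of boundary components. This case is known \cite{BL,BZ}. Our proof of it uses neither a flow nor minimal hypersurfaces.
\item[(ii)] Suppose that $\Sigma$, with its metric and spin structure, bounds a compact spin manifold with nonnegative scalar curvature and boundary mean curvature $H_0>0$. A theorem of Hijazi--Montiel \cite{HM} says that $H_0$ is then admissible. For instance, if $\Sigma$ is isometric to a strictly convex hypersurface of $\mathbb{R}^n$ with mean curvature $H_0$, and $0\le H\le H_0$, then
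$$\madm\ge\frac12\Big(\frac{|\Sigma|_*}{\omega}\Big)^{s}\min_\Sigma\Big(1-\frac{H^2}{H_0^2}\Big).$$
\item[(iii)] If the scalar curvature $R_\Sigma$ of $\Sigma$ is positive, then $H_0=(R_\Sigma/s)^{1/2}$ is admissible, as one sees by integrating \eqref{L2} below. For $n\le7$ and connected $\Sigma$, McCormick--Miao \cite{MM} derived inequalities of the form \eqref{DP} from \eqref{RPI}, under pointwise conditions on $H$ and $R_\Sigma$.
\end{itemize}
\end{Remark}

The right side of \eqref{DP} suggests a quasi-local mass. Let $S$ be a closed two-sided hypersurface with $H>0$ in a spin manifold. Let $\lambda(S)$ be the least $\lambda\ge0$ for which $D_S\phi=\frac\lambda2H\phi$ has a nonzero solution. When $\lambda(S)>0$, set
$$\mD(S):=\frac12\Big(\frac{|S|}{\omega}\Big)^{s}\Big(1-\frac1{\lambda(S)^2}\Big).$$
The shape of this formula is due to Jauregui \cite{J}, who for $n=3$ used a threshold for the existence of fill-ins in place of $\lambda(S)$. The eigenvalue is the one studied in \cite{HM}. By that paper, $\mD(S)\ge0$ when $S$ bounds a compact domain with $R\ge0$, and $\mD(S)=0$ when the domain lies in $\mathbb{R}^n$. If $S$ is a $2$-sphere, B\"ar's estimate \cite{Ba} for the metric $H^2g|_S$ reads $\lambda(S)^2\int_SH^2\ge16\pi$, so $\mD(S)$ is at least the Hawking mass. We show that $\mD$ has the two main properties of the Hawking mass in every dimension.

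\begin{Theorem}\label{thm:geroch}\
\begin{itemize}
\item[(i)] Let $S_t$, $t\ge0$, be a smooth inverse mean curvature flow of closed, possibly disconnected hypersurfaces in a spin $n$-manifold with $R\ge0$. If $\mD(S_0)\ge0$, then $\mD(S_t)$ is nondecreasing.
\item[(ii)] Let $(M^n,g)$ be an exterior region whose boundary is outward minimizing, with $H>0$ and $\mD(\Sigma)\ge0$. Then $\madm\ge\mD(\Sigma)$. If $\Sigma$ is connected and strictly outward minimizing and $\madm=\mD(\Sigma)>0$, then $(M,g)$ is a Schwarzschild manifold outside a round sphere.
\end{itemize}
\end{Theorem}

Theorem \ref{thm:main} comes from a monotone quantity. Let $\Lambda=(1-\rho)^{-1/2}$. If $u$ has critical points, we cut $\Lambda$ off to $1$ in an arbitrarily small neighborhood of them, as described in Section \ref{sec:reg}. In \eqref{defD} we define a linear elliptic operator on spinors of the form
$$\cD=\nu\cdot\n_\nu+\Lambda\sum_{i=1}^{n-1}e_i\cdot\n_{e_i}+(\text{terms of order zero}),$$
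where $\nu=\n u/|\n u|$ and the $e_i$ are tangent to the level sets. Near the critical set, $\cD$ is the Dirac operator of $M$.

\begin{Theorem}\label{thm:mono}
Let $(M^n,g)$ be an exterior region, let $1<p<n$ and $\mu\ge0$, and assume \eqref{small}. For every solution $\psi\in H^1_{loc}(M)$ of $\cD\psi=0$, the function
\begin{equation}\label{defF}
F(t):=\int_{\Sigma_t}\Big(\la D_{\Sigma_t}\psi,\psi\ra-\frac12\Lambda H|\psi|^2\Big)
\end{equation}
is nondecreasing on the set of regular values $t\in[0,1)$ of $u$. If $\mu>0$ and $F$ is constant for some $\psi\not\equiv0$, then $(M,g)$ is the Schwarzschild manifold of mass $\mu$ outside a round sphere.

If \eqref{bdry} also holds, there is a solution $\psi\not\equiv0$ with
\begin{equation}\label{ends}
F(0)\ge0,\qquad \lim_{t\to1}F(t)=\frac{(n-1)\omega}{2}(\madm-\mu).
\end{equation}
\end{Theorem}

Let us explain the approach. As in \cite{XYZ}, we take a quantity with undetermined coefficients and fit it to the Schwarzschild model. There the coefficients are functions of the level and solve a system of ODEs. Here the coefficient is a spinor and solves an elliptic system. The derivative of $\int H|\psi|^2$ contains the term $R_{\Sigma_t}|\psi|^2$, and the Lichnerowicz formula of the level set cancels it pointwise. This is why the topology of $\Sigma_t$ plays no role. The passage $p\to1$ follows the strategy of \cite{AFM,AMMO}.

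The method has two limits. It needs a spin structure. Also, for fixed $p$, condition \eqref{small} excludes a neighborhood of the Schwarzschild horizon, so we do not obtain a higher dimensional form of the sharp mass-to-$p$-capacity inequality of \cite{XYZ}.

Section 2 contains the model and the basic identity. Sections 3 and 4 treat monotonicity and rigidity, and Section 5 computes the limit at infinity. The main results are proved in Section 6, and the equation $\cD\psi=0$ is solved in the Appendix.

\section{The Schwarzschild model and a divergence identity}

The Schwarzschild manifold of mass $m\ge0$ outside a round sphere is
$$\Big([\ell_0,\infty)\times\mathbb{S}^{n-1},\ \frac{d\ell^2}{1-2m\ell^{2-n}}+\ell^2g_{\mathbb{S}^{n-1}}\Big),\qquad \ell_0>0,\quad \ell_0^{n-2}\ge2m.$$
In this manifold $\omega\ell^{n-1}|\n u|^{p-1}=\capa_p$. For $\mu=m$ we therefore have
\begin{equation}\label{model}
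\rho=2m\ell^{2-n},\qquad H=\frac{n-1}{\ell}\sqrt{1-\rho}.
\end{equation}
The least nonnegative Dirac eigenvalue of the sphere of radius $\ell$ is $\frac{n-1}{2\ell}$. Hence $H_0=(n-1)/\ell_0$ is admissible, and the integrand of \eqref{defF} vanishes for first eigenspinors. This dictates the choice of $\rho$ and $\Lambda$.

Now let $(M,g)$ be any Riemannian spin manifold, with Dirac operator $D$. We write $\la\cdot,\cdot\ra$ for the real part of the Hermitian product. Clifford multiplication is skew and satisfies $Y\cdot Y\cdot=-|Y|^2$.

Consider an open set foliated by hypersurfaces with unit normal $\nu$. In this section $\Sigma$ stands for any leaf, and $e_1,\dots,e_{n-1}$ is an orthonormal frame tangent to the leaves. For tangent $Y$ put
$$AY=\n_Y\nu,\qquad H=\operatorname{tr}A,\qquad a=\n_\nu\nu,\qquad c(Y)=\nu\cdot Y\cdot,$$
and let $\Ao$ be the traceless part of $A$. The restricted spinor bundle, with the skew Clifford multiplication $c$ and the connection $\n^\Sigma_Y=\n_Y-\frac12c(AY)$, consists of one or two copies of the spinor bundle of $\Sigma$. Its Dirac operator $D_\Sigma=\sum c(e_i)\n^\Sigma_{e_i}$ anticommutes with multiplication by $\nu$. With $B=\sum c(e_i)\n_{e_i}$, we have
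\begin{equation}\label{split}
D_\Sigma=B+\tfrac12H,\qquad \nu\cdot D=B-\n_\nu.
\end{equation}

For a spinor field $\psi$, the traceless parts of the two tangential derivatives are
$$T_Y=\n_Y\psi+\frac{c(Y)B\psi}{n-1},\qquad P_Y=\n^\Sigma_Y\psi+\frac{c(Y)D_\Sigma\psi}{n-1}=T_Y-\tfrac12c(\Ao Y)\psi.$$
Since $c$ is skew,
\begin{equation}\label{TP}
\la\psi,T_Y\ra=\la\psi,P_Y\ra=\la\psi,\n_Y\psi\ra.
\end{equation}
Define a vector field $W$, and a vector field $V$ tangent to the leaves, by
$$\la W,Y\ra=\la\psi,\n_Y\psi+Y\cdot D\psi\ra,\qquad \la V,Y\ra=\la\psi,\n^\Sigma_Y\psi+c(Y)D_\Sigma\psi\ra.$$
By \eqref{split}, the Lichnerowicz formulas of $M$ and of $\Sigma$ read
\begin{align}
\dv W&=|\n\psi|^2-|D\psi|^2+\tfrac14R|\psi|^2\nonumber\\
&=|T|^2-s|B\psi|^2+2\la B\psi,\n_\nu\psi\ra+\tfrac14R|\psi|^2,\label{L1}\\
\dv_\Sigma V&=|P|^2-s|D_\Sigma\psi|^2+\tfrac14R_\Sigma|\psi|^2.\label{L2}
\end{align}

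Let $\Lambda$ be any smooth function, and let $b$ be the tangential part of $\n\Lambda$. We set
\begin{align*}
E&=D_\Sigma\psi-\tfrac12\Lambda H\psi,\\
N&=\n_\nu\psi-\tfrac s2(\Lambda^2-1)H\psi+\tfrac12c\big((\Lambda-1)a-sb\big)\psi,\\
X&=W+(\Lambda-1)Z,\qquad\text{where }Z=V-\tfrac12|\psi|^2(H\nu-a).
\end{align*}

\begin{Proposition}\label{prop:id}
We have $\la X,\nu\ra=\la E,\psi\ra$ and
\begin{equation}\label{id}
\begin{aligned}
\dv X={}&\tfrac14\Lambda R|\psi|^2+|T|^2+(\Lambda-1)\big(|P|^2+\tfrac14|\Ao|^2|\psi|^2\big)\\
&+\tfrac12\la a,b\ra|\psi|^2+\la\psi,T_b\ra+\la E,2N-s\Lambda E\ra\\
&-\tfrac14H\big(2\partial_\nu\Lambda+s\Lambda(\Lambda^2-1)H\big)|\psi|^2.
\end{aligned}
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{split}, $\la W,\nu\ra=\la\psi,B\psi\ra$ and $B\psi=E+\frac12(\Lambda-1)H\psi$. This gives the first claim.

The Ricci identity and the Gauss equation give
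$$\dv(H\nu-a)=H^2-|A|^2-\operatorname{Ric}(\nu,\nu)=\tfrac12\big(R_\Sigma-R+sH^2-|\Ao|^2\big).$$
Also $\dv V=\dv_\Sigma V-\la V,a\ra$, and for tangent $Y$,
\begin{equation}\label{VY}
\la V,Y\ra=\la\psi,\n_Y\psi\ra-\la c(Y)\psi,E\ra.
\end{equation}
When we combine these with \eqref{L2}, the terms $R_\Sigma|\psi|^2$ cancel, and so do the terms $\la\psi,\n_a\psi\ra$. What remains is
\begin{equation}\label{divZ}
\begin{aligned}
\dv Z={}&|P|^2-s|D_\Sigma\psi|^2+\tfrac14\big(R+|\Ao|^2-sH^2\big)|\psi|^2\\
&+\la c(a)\psi,E\ra-H\la\psi,\n_\nu\psi\ra.
\end{aligned}
\end{equation}
The definition of $T$ gives
$$\la\psi,T_Y\ra=\la\psi,\n_Y\psi\ra-\tfrac1{n-1}\la c(Y)\psi,E\ra.$$
Thus the first equality in \eqref{TP} holds for every $\psi$, while the second is to be read at points where $E=0$; only the first is used below. With \eqref{VY} we get $\la V,b\ra=\la\psi,T_b\ra-s\la c(b)\psi,E\ra$, and so
\begin{equation}\label{dLZ}
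\la\n\Lambda,Z\ra=\la\psi,T_b\ra-s\la c(b)\psi,E\ra+\tfrac12\big(\la a,b\ra-H\partial_\nu\Lambda\big)|\psi|^2.
\end{equation}

Now $\dv X$ is the sum of \eqref{L1}, $(\Lambda-1)$ times \eqref{divZ}, and \eqref{dLZ}. The terms containing $\n_\nu\psi$ add up to $2\la E,\n_\nu\psi\ra$. Expanding $B\psi$ and $D_\Sigma\psi$ in terms of $E$, we find
\begin{multline*}
|B\psi|^2+(\Lambda-1)\big(|D_\Sigma\psi|^2+\tfrac14H^2|\psi|^2\big)\\
=\Lambda|E|^2+(\Lambda^2-1)H\la E,\psi\ra+\tfrac14\Lambda(\Lambda^2-1)H^2|\psi|^2.
\end{multline*}
This expression enters with the factor $-s$, and \eqref{id} follows.
\end{proof}

For $\Lambda>0$ we define
\begin{equation}\label{defD}
\cD\psi:=\nu\cdot(N-\Lambda E),\qquad \cQ(\psi):=\dv X+\Lambda^{-1}|\cD\psi|^2.
\end{equation}
The principal part of $\cD$ is the one displayed in the Introduction, so $\cD$ is elliptic. We also define a connection $\widehat\n$ by
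$$\widehat\n_\nu\psi=N,\qquad \widehat\n_Y\psi=\n_Y\psi+\frac{(\Lambda-1)H}{2(n-1)}c(Y)\psi=T_Y-\frac{c(Y)E}{n-1}\quad(Y\perp\nu).$$
It satisfies $|\widehat\n\psi|^2=|N|^2+|T|^2+\frac1{n-1}|E|^2$. On an open set where $\Lambda\equiv1$, none of these objects depends on the foliation:
\begin{equation}\label{Lone}
X=W,\qquad \cD=D,\qquad \widehat\n=\n,\qquad \cQ(\psi)=|\n\psi|^2+\tfrac14R|\psi|^2.
\end{equation}

The equality cases will use the following standard fact.

\begin{Lemma}\label{lem:killing}
Suppose that $P=0$, $E=0$ and $\psi\not\equiv0$ on a connected leaf. Then $|\psi|$ and $\Lambda H$ are constant on that leaf, and $R_\Sigma=s\Lambda^2H^2$.
\end{Lemma}

\begin{proof}
With $f=\frac12\Lambda H$ we have $\n^\Sigma_Y\psi=-\frac{f}{n-1}c(Y)\psi$, so $|\psi|$ is constant. The formula $D_\Sigma^2=(\n^\Sigma)^*\n^\Sigma+\frac14R_\Sigma$ becomes
$$s\,c(\n^\Sigma f)\psi=\big(\tfrac14R_\Sigma-sf^2\big)\psi.$$
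The two sides are orthogonal, so both vanish.
\end{proof}

\section{Monotonicity}

We now foliate the regular set of $u$ by level sets. Equation \eqref{plap} says that $H=-(p-1)\partial_\nu\log|\n u|$, and $a$ is the tangential part of $\n\log|\n u|$. Hence
\begin{equation}\label{drho}
\n\rho=s\rho\big((p-1)a-H\nu\big).
\end{equation}

\subsection{The case without critical points}
The next lemma is stated in a form that also covers the regularization.

\begin{Lemma}\label{lem:pos}
Let $\chi,\zeta\ge0$ be smooth functions on the regular set of $u$. Assume that, for a constant $\theta\in(0,1)$,
\begin{equation}\label{chi}
\n\chi=s(\chi+\zeta)\big((p-1)a-H\nu\big),\qquad (p-1)s(\chi+\zeta)\le4\theta^2(1-\chi).
\end{equation}
Put $\Lambda=(1-\chi)^{-1/2}$ and $\kappa=\frac12(p-1)s\Lambda^3(\chi+\zeta)$. Then there is a constant $c_0>0$ such that
\begin{equation}\label{Qpos}
\begin{aligned}
\cQ(\psi)\ge{}& c_0\big(|\widehat\n\psi|^2+(\Lambda-1)|P|^2+\kappa|a|^2|\psi|^2\big)\\
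&+\tfrac14\big(\Lambda R+(\Lambda-1)|\Ao|^2+s\Lambda^3\zeta H^2\big)|\psi|^2.
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{chi}, $\sup\chi<1$, so $\Lambda\ge1$ is bounded. Moreover,
$$b=\kappa a,\qquad \kappa\le2\theta^2\Lambda,\qquad 2\partial_\nu\Lambda=-s\Lambda^3(\chi+\zeta)H.$$
Since $\Lambda^2-1=\Lambda^2\chi$, the last line of \eqref{id} equals $\frac s4\Lambda^3\zeta H^2|\psi|^2$. Next,
$$\la E,2N-s\Lambda E\ra+\Lambda^{-1}|N-\Lambda E|^2=\Lambda^{-1}|N|^2+\frac{\Lambda}{n-1}|E|^2.$$
The only term without a sign is $\la\psi,T_b\ra$. Put $G=|T|^2+(\Lambda-1)|P|^2$. Then $\Lambda\min(|T|,|P|)^2\le G$. Since $\la\psi,T_b\ra=\la\psi,P_b\ra$, we obtain
$$|\la\psi,T_b\ra|\le\kappa|a||\psi|\sqrt{G/\Lambda}\le\theta\sqrt{2\kappa}\,|a||\psi|\sqrt G\le\theta\big(G+\tfrac12\kappa|a|^2|\psi|^2\big).$$
The expression in the last bracket occurs in \eqref{id} with coefficient $1$. This proves \eqref{Qpos}.
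\end{proof}

If $\n u\neq0$ on $M$, then \eqref{drho} and \eqref{small} show that $\chi=\rho$ and $\zeta=0$ satisfy \eqref{chi}. By Proposition \ref{prop:id}, $F(t)$ is the flux of $X$ through $\Sigma_t$. So for $\cD\psi=0$ and $t_1<t_2$,
\begin{equation}\label{mono}
F(t_2)-F(t_1)=\int_{\{t_1<u<t_2\}}\cQ(\psi)\ge0.
\end{equation}
Here $\psi$ is smooth in the interior by ellipticity. For $t_1=0$ we regard $F(0)$ as a continuous quadratic form on $H^{1/2}(\Sigma)$, and \eqref{mono} follows by approximation in $H^1$.

\subsection{Regularization at the critical set}\label{sec:reg}
We leave $u$ unchanged and modify only $\Lambda$. Let $K\subset M\setminus\Sigma$ be a compact neighborhood of the critical set. If $\mu=0$, put $\chi=\zeta=0$. Otherwise choose $\delta>0$ with $\rho>\delta$ on $\partial K$. Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[\delta,\infty)$, with $0\le y\,\eta'(y)\le1$. Define
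$$(\chi,\zeta)=\big(\rho\,\eta(\rho),\ \rho^2\eta'(\rho)\big)\ \text{ on }K,\qquad (\chi,\zeta)=(\rho,0)\ \text{ on }M\setminus K.$$
Both functions are smooth on $M$, and they vanish near the critical set because $\rho$ is continuous. We have $\chi\le\rho$ and $\zeta\le\delta$. By \eqref{drho} and \eqref{small}, condition \eqref{chi} holds once $\delta$ is small.

From now on $\Lambda=(1-\chi)^{-1/2}$. It equals $(1-\rho)^{-1/2}$ outside $K$ and $1$ near the critical set. By \eqref{Lone}, $X$, $\cD$, $\widehat\n$ and $\cQ$ extend smoothly across the critical set, and
\begin{equation}\label{coer}
\cQ(\psi)\ge c_0|\widehat\n\psi|^2+\tfrac14\Lambda R|\psi|^2\quad\text{on all of }M,
\end{equation}
where we take $c_0\le1$. So \eqref{mono} holds for any two regular values, whatever the size of the critical set. This proves the monotonicity in Theorem \ref{thm:mono}.

\section{Rigidity}

Let $\mu>0$, and suppose that $F$ is constant for a solution $\psi\not\equiv0$. All values near $0$ and near $1$ are regular, so $\cQ(\psi)\equiv0$. Then $\widehat\n\psi=0$, and $\psi$ has no zeros.

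Let $t_0\in[0,1)$ be the least number such that $\chi>0$ on $U=\{u>t_0\}$. There are no critical points in $U$. By \eqref{asym}, the level sets in $U$ are therefore diffeomorphic to $\mathbb{S}^{n-1}$. Since $\Lambda>1$ and $\kappa>0$ in $U$, inequality \eqref{Qpos} gives
$$a=0,\qquad \Ao=0,\qquad P=0,\qquad E=0,\qquad \zeta H=0\qquad\text{in }U.$$
As $a=0$, both $|\n u|$ and $H$ are functions of $u$. Together with $\Ao=0$, this shows that
$$g=dz^2+\ell(z)^2\gamma\quad\text{on }U$$
for a fixed metric $\gamma$ on $\mathbb{S}^{n-1}$, which we normalize to have volume $\omega$. Then $\omega\ell^{n-1}|\n u|^{p-1}=\capa_p$, so $\rho=2\mu\ell^{2-n}$.

By \eqref{asym}, $\ell/r\to1$ and $\ell'=\ell H/(n-1)\to1$ at infinity. The curvature of $g$ is $o(r^{-2})$, so the Gauss equation shows that $\gamma$ has constant sectional curvature $1$. Lemma \ref{lem:killing} now gives $\Lambda^2(\ell')^2=1$, and hence $\ell'=1/\Lambda>0$ throughout $U$. Thus $H>0$ and $\zeta=0$. By \eqref{drho} and \eqref{chi}, the ratio $\chi/\rho$ is constant in $U$, and it equals $1$ near infinity. Therefore
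$$(\ell')^2=1-2\mu\ell^{2-n},$$
and $U$ is a Schwarzschild region of mass $\mu$.

It remains to show that $t_0=0$. As $u$ decreases to $t_0$, the function $\chi=2\mu\ell^{2-n}$ increases. If $t_0>0$, every point of $\{u=t_0\}$ lies in $\overline U$ by the strong maximum principle, so $\chi>0$ on $\{u\ge t_0\}$. By compactness, $\chi>0$ on $\{u>t_0-\varepsilon\}$ for some $\varepsilon>0$. This contradicts the choice of $t_0$, and the rigidity statement of Theorem \ref{thm:mono} follows.

\section{Asymptotic behavior}

Extend $r$ to a positive function on $M$. Let $\cH$ be the completion of the compactly supported smooth spinors, not required to vanish on $\Sigma$, in the norm $\|\n\xi\|_{L^2}$. Hardy's inequality $\|\xi/r\|_{L^2}\le C\|\n\xi\|_{L^2}$ holds on $\cH$, and the trace map $\cH\to H^{1/2}(\Sigma)$ is bounded.

Fix a smooth spinor $\psi_0$ that vanishes near $\Sigma$ and, near infinity, is a constant unit spinor with respect to the orthonormalized coordinate frame. Then $\n\psi_0=O(r^{-1-\tau})$. For an arbitrary spinor $\psi$, we denote the integral \eqref{defF} by $F_\psi(t)$.

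\begin{Proposition}\label{prop:mass}
Assume \eqref{small}. For every $\psi\in\psi_0+\cH$,
\begin{equation}\label{mass}
\frac{(n-1)\omega}{2}(\madm-\mu)=F_\psi(0)+\int_M\cQ(\psi)-\int_M\Lambda^{-1}|\cD\psi|^2,
\end{equation}
and both integrals are finite. For $\psi\in\cH$ the same holds with $0$ on the left.
\end{Proposition}

\begin{proof}
By \eqref{asym} and \eqref{rho}, $\nu=\partial_r+o(1)$ and
\begin{equation}\label{decay}
\begin{gathered}
\Lambda-1=(\mu+o(1))\,r^{2-n},\qquad H=\frac{n-1+o(1)}{r},\\
|\Ao|+|a|=o(r^{-1}),\qquad |b|=o(r^{1-n}).
\end{gathered}
\end{equation}
Suppose first that $\psi$ is smooth and equals $\psi_0$ near infinity. By Witten's computation \cite{W,B}, the flux of $W$ through large coordinate spheres tends to $\frac12(n-1)\omega\,\madm$. The field $V$ is $O(r^{-1})$ and orthogonal to $\nu$. So the component of $Z$ normal to these spheres is $-\frac{n-1}{2r}+o(r^{-1})$, and the flux of $(\Lambda-1)Z$ tends to $-\frac12(n-1)\omega\mu$.

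Furthermore, $\cD\psi_0=O(r^{-1-\tau})+O(r^{1-n})$ is in $L^2$. Since $\cQ\ge0$, the divergence theorem and monotone convergence give \eqref{mass}. In particular $\int_M\cQ(\psi_0)<\infty$.

At each point, $\cQ$ is a nonnegative quadratic form in the $1$-jet of the spinor. By \eqref{id} and \eqref{decay},
$$\cQ(\xi)+|\cD\xi|^2\le C\big(|\n\xi|^2+r^{-2}|\xi|^2\big).$$
Hardy's inequality and the triangle inequality for $(\int_M\cQ)^{1/2}$ show that every term of \eqref{mass} is continuous on $\psi_0+\cH$. The first claim follows by density. The second is proved in the same way, with no flux at infinity.
\end{proof}

\section{Applications and proof of main results}

\noindent{\it Proof of Theorems \ref{thm:mono} and \ref{thm:main}.}
Monotonicity and rigidity were proved in Sections 3 and 4. Under \eqref{small} and \eqref{bdry}, Proposition \ref{prop:solve} provides $\psi\in\psi_0+\cH$ with $\cD\psi=0$ and $F(0)\ge0$. It is nonzero because $\psi_0\notin\cH$. Then \eqref{mass} becomes
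\begin{equation}\label{witten}
\frac{(n-1)\omega}{2}(\madm-\mu)=F(0)+\int_M\cQ(\psi)\ge0.
\end{equation}
Together with \eqref{mono}, this gives \eqref{ends} and $\madm\ge\mu$. If $\madm=\mu>0$, then $F\equiv0$ and Section 4 applies. The converse in Theorem \ref{thm:main} is immediate. \qed

\medskip

To let $p\to1$ we need two estimates on the solution $u_p$ of \eqref{plap}. Both are essentially known \cite{KN,FM}, and we give the short arguments.

\begin{Lemma}\label{lem:limit}
We have
$$\limsup_{p\to1}\,\sup_M|\n u_p|^{p-1}\le1,\qquad \liminf_{p\to1}\capa_p\ge|\Sigma|_*.$$
\end{Lemma}

\begin{proof}
Let $1<p\le2$. Let $d$ be the distance to $\Sigma$, and choose $d_0\in(0,1]$ so that $d$ is smooth on the collar $\{d\le d_0\}$. Choose $C_0\ge1/d_0$ with $|\Delta d|\le C_0$ there, and put $L=C_0/(p-1)$. The function $2(1-e^{-Ld})$ is $p$-superharmonic in the collar, vanishes on $\Sigma$ and exceeds $1$ on $\{d=d_0\}$. By comparison,
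$$0\le u_p\le2L\min(d,d_0)\quad\text{on }M.$$
We use the estimate of Kotschwar--Ni \cite[Theorem 1.1]{KN}. It says that a positive $p$-harmonic function $v$ on a ball of radius $\varrho\le1$ satisfies $(p-1)|\n\log v|\le C/\varrho$ at the center. For $1<p\le2$, the constant depends only on $n$ and a lower bound for the sectional curvature. Taking $v=u_p$ and $\varrho=\frac12\min(d,d_0)$ gives $|\n u_p|\le C'(p-1)^{-2}$, with $C'$ independent of $p$. This proves the first claim.

For the second, let $0\le f\le1$ be smooth and compactly supported, with $f=1$ on $\Sigma$. Put
$$q=\frac{p(n-1)}{n-p},\qquad \varepsilon=\frac{n(p-1)}{p(n-1)},\qquad I=\int_M|\n f^q|.$$
The coarea formula gives $I\ge|\Sigma|_*$. Let $C_S$ be the constant in the $L^1$ Sobolev inequality of $M$. By H\"older's inequality,
$$I\le q\|\n f\|_{L^p}\Big(\int_Mf^{\frac{qn}{n-1}}\Big)^{\frac{p-1}{p}}\le q\|\n f\|_{L^p}(C_SI)^{\varepsilon}.$$
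Hence $|\Sigma|_*^{1-\varepsilon}\le qC_S^\varepsilon\capa_p^{1/p}$. As $p\to1$ we have $q\to1$ and $\varepsilon\to0$, and the claim follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:penrose}.}
Theorem \ref{thm:main} with $\mu=0$ gives $\madm\ge0$. Now let $\mu$ be any positive number smaller than the right side of \eqref{DP}. By Lemma \ref{lem:limit},
$$\limsup_{p\to1}\,\sup_M\rho\le2\mu\Big(\frac{\omega}{|\Sigma|_*}\Big)^s<1-k^2.$$
So for $p$ near $1$, condition \eqref{small} holds and $\sqrt{1-\rho}>k$. Since $H\le kH_0$ and $H_0\ge0$, condition \eqref{bdry} holds too. Theorem \ref{thm:main} gives $\madm\ge\mu$, which proves \eqref{DP}.

By \eqref{model}, equality holds in the Schwarzschild model with $H_0=(n-1)/\ell_0$ and $k^2=1-2m\ell_0^{2-n}$. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:geroch} (i).}
Identify the spinors on different $S_t$ by parallel transport along the flow lines. This gives smooth families of symmetric forms
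$$\mathcal{A}_t(\phi,\phi')=\int_{S_t}\la D_{S_t}\phi,\phi'\ra,\qquad \mathcal{B}_t(\phi,\phi')=\frac12\int_{S_t}H\la\phi,\phi'\ra.$$
The spectrum of $\mathcal{A}_t$ with respect to $\mathcal{B}_t$ is discrete and symmetric. The number $\lambda(t)=\lambda(S_t)$ is its distance from $0$, so it is continuous in $t$.

Fix $t$ and let $t_j\to t$ with $t_j\neq t$. Choose eigenspinors $\phi_j$ for $\lambda(t_j)$ with $\mathcal{B}_{t_j}(\phi_j,\phi_j)=1$. By elliptic estimates, a subsequence converges smoothly to a normalized eigenspinor $\phi$ for $\lambda=\lambda(t)$. We have
$$(\mathcal{A}_{t_j}-\lambda(t_j)\mathcal{B}_{t_j})(\phi_j,\phi)=0=(\mathcal{A}_t-\lambda\mathcal{B}_t)(\phi_j,\phi).$$
Subtracting, we get along the subsequence
$$\lim_{j\to\infty}\frac{\lambda(t_j)-\lambda}{t_j-t}=(\dot{\mathcal{A}}_t-\lambda\dot{\mathcal{B}}_t)(\phi,\phi).$$
Apply Proposition \ref{prop:id} to the foliation by the flow, the constant $\Lambda=\lambda$ and the parallel extension of $\phi$. The right side above is the derivative of the flux of $X$, which is $\int_{S_t}H^{-1}\dv X$. Since $b=0$ and $E=0$ on $S_t$, the limit equals
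\begin{equation}\label{dlam}
-\frac s2\lambda(\lambda^2-1)+\int_{S_t}\frac1H\Big(\frac{\lambda R}{4}|\phi|^2+|T|^2+(\lambda-1)\big(|P|^2+\tfrac14|\Ao|^2|\phi|^2\big)\Big).
\end{equation}
Thus every Dini derivative of $\lambda$ has the form \eqref{dlam}.

On a compact time interval, \eqref{dlam} is at least $-C(1-\lambda)$ whenever $\lambda<1$. By Gronwall's inequality, the condition $\lambda\ge1$ is preserved. For $\lambda\ge1$ the integral is nonnegative, so all Dini derivatives are at least $-\frac s2\lambda(\lambda^2-1)$. This says that $e^{st}(1-\lambda^{-2})$ is nondecreasing. Since $|S_t|=e^t|S_0|$, the claim follows. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:geroch} (ii).}
The inequality is Theorem \ref{thm:penrose} with $H_0=\lambda(\Sigma)H$ and $k=1/\lambda(\Sigma)$.

In the equality case, let $S_t$ be the smooth inverse mean curvature flow starting from $\Sigma$. For small $t$ it coincides with the weak flow, by \cite[Lemma 2.4]{HI}, so $S_t$ is outward minimizing. Then $\madm\ge\mD(S_t)\ge\mD(\Sigma)=\madm$. Hence for each small $t$, the integral in \eqref{dlam} vanishes for some eigenspinor. As $\lambda>1$, Lemma \ref{lem:killing} shows that $H$ is constant on $S_t$, that $\Ao=0$, and that $R_{S_t}=s\lambda^2H^2$.

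A collar of $\Sigma$ is therefore a warped product $dz^2+\ell^2\gamma$, where we may take $R_\gamma=(n-1)(n-2)$, and $\ell'=1/\lambda$. Since $\mD(S_t)$ is constant,
$$(\ell')^2=1-(\ell_0/\ell)^{n-2},\qquad\text{where}\quad \frac12\Big(\frac{\ell_0^{n-1}\operatorname{vol}(\gamma)}{\omega}\Big)^s=\madm.$$
This metric is scalar flat and continues smoothly inward to the minimal hypersurface $\{\ell=\ell_0\}$. Attach this piece to $M$. The new boundary is outward minimizing, because $\Sigma$ is outward minimizing and $\ell\ge\ell_0$ on the attached piece.

The enlarged manifold attains equality in \eqref{RPI}. By the rigidity statement for \eqref{RPI}, proved in \cite{BL} for spin manifolds with $n\le7$ and in \cite{BZ} in general, it is a Schwarzschild manifold. Finally, $\Sigma$ is at constant distance from the horizon, so it is a round sphere. \qed

\appendix

\section{Solving the spinor equation}

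\begin{Proposition}\label{prop:solve}
Under \eqref{small} and \eqref{bdry}, there is $\psi\in\psi_0+\cH$ with $\cD\psi=0$ and $F_\psi(0)\ge0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the boundary condition.}
Let $w=H_0/2$ on the components of $\Sigma$ where $H_0>0$, and $w=1$ on the others. The solutions of $D_\Sigma\phi_j=\lambda_jw\phi_j$ provide an orthonormal basis of $L^2(\Sigma,w\,dA)$. Let $\cH_+\subset\cH$ be the closed subspace of spinors whose trace has no component with $\lambda_j<0$.

On the components where $H_0>0$, the nonnegative $\lambda_j$ are at least $1$. Also $\Lambda=(1-\rho)^{-1/2}$ on $\Sigma$. So for $\xi\in\cH_+$, condition \eqref{bdry} gives
\begin{equation}\label{bpos}
F_\xi(0)\ge\frac12\int_\Sigma(H_0-\Lambda H)|\xi|^2\ge0.
\end{equation}
It suffices to prove that $\cD:\cH_+\to L^2$ is an isomorphism. Indeed, we can then solve $\cD\xi=-\cD\psi_0$ and take $\psi=\psi_0+\xi$, which has the same trace as $\xi$.

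\emph{Step 2: $\cD$ is bounded below on $\cH_+$.}
By Proposition \ref{prop:mass}, \eqref{coer} and \eqref{bpos},
$$\int_M|\cD\xi|^2\ge c_0\int_M|\widehat\n\xi|^2\qquad\text{for }\xi\in\cH_+.$$
By \eqref{decay}, $\widehat\n-\n$ is a smooth term of order zero and of size $O(r^{1-n})$. By Hardy's inequality and Rellich's theorem, it is compact from $\cH$ to $L^2$. Hence $\widehat\n$ is bounded below on $\cH$ as soon as it is injective there.

If $\widehat\n\xi=0$ and $\xi\not\equiv0$, then $\xi$ has no zeros and $|\n\log|\xi||\le Cr^{1-n}$. Integration along rays shows that $|\xi|$ is bounded away from zero at infinity. This contradicts $\xi/r\in L^2$.

\emph{Step 3: reduction to $D$.}
For $\sigma\in[0,1]$, replace $(\chi,\zeta)$ by $(\sigma\chi,\sigma\zeta)$. This preserves \eqref{chi} and the inequality $\Lambda H\le H_0$. We obtain a norm continuous family of operators $\cH_+\to L^2$ that joins $D$ to $\cD$. Each of them is bounded below by Step 2, so they are semi-Fredholm with a common index. It remains to show that $D:\cH_+\to L^2$ has nonnegative index.

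\emph{Step 4: the index of $D$.}
Extend $w$ to a smooth positive function on $M$ that equals $1$ outside a compact set. Put $\tilde g=w^2g$ and $\tilde\xi=w^{-(n-2)/2}\xi$. Under the usual identification of spinor bundles, conformal covariance gives
$$\tilde D_\Sigma\tilde\xi=w^{-n/2}D_\Sigma\xi,\qquad \tilde D\tilde\xi=w^{-n/2}\big(D\xi+\tfrac12\n\log w\cdot\xi\big).$$
By the first formula, $\cH_+$ corresponds to the Atiyah--Patodi--Singer condition that the trace lie in the nonnegative spectral subspace of $\tilde D_\Sigma$. By the second, $\tilde D$ with this condition differs from $D|_{\cH_+}$ by isomorphisms and a compact operator. The two therefore have the same index.

Let $\varphi\in L^2$ be orthogonal to the range of $\tilde D$. Weak solutions of the adjoint Atiyah--Patodi--Singer problem are smooth up to the boundary \cite{BB}. Thus $\tilde D\varphi=0$, and $\tilde\nu\cdot\varphi|_\Sigma$ lies in the negative spectral subspace of $\tilde D_\Sigma$. Since $\tilde\nu$ anticommutes with $\tilde D_\Sigma$, the trace of $\varphi$ lies in the positive spectral subspace. Interior estimates on the end give $\n\varphi\in L^2$, so $\varphi\in\cH$. Hence $\varphi$ belongs to the kernel of $\tilde D$ with the boundary condition above. The cokernel is contained in the kernel, and the index is nonnegative.
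\end{proof}

\end{document}
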